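\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\define}[1]{\emph{#1}}
\newcommand{\from}{\colon}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{Borel paradoxical decompositions via flows and games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that Tarski's alternative holds with Borel pieces for groups with
  two generators: every Borel action of such a group either preserves a
  finitely additive probability measure on the Borel sets, or has a Borel
  paradoxical decomposition. We also show that this is false for groups with
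  three generators. For a group with $n \geq 2$ generators, the absence of
  such a measure implies that $n-1$ copies of the space are Borel
  paradoxical, and $n-1$ is optimal for every $n$. Finally, we determine all
  universal laws of Borel equidecomposability. They are the consequences of
  the commutative monoid axioms and the Schr\"oder-Bernstein theorem.
\end{abstract}

\maketitle

\section{Introduction}

Tarski's theorem says that an invariant measure is the only obstruction to a
paradox. If a group acts on a set $X$, then either it preserves a finitely
additive probability measure defined on all subsets of $X$, or $X$ has a
paradoxical decomposition (see \cite[Corollary 9.2]{W}). The pieces are
obtained from the axiom of choice, and it is natural to ask how definable
they can be. Marks and Unger \cite{MU} proved that for an action by Borel
automorphisms on a Polish space, they can always be taken to have the Baire
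property. They cannot always be taken to be Borel. Conley, Jackson, Marks,
Seward and Tucker-Drob \cite{CJMST} found a paradoxical action which
preserves a finitely additive probability measure on the Borel sets.

This leaves the question of whether Tarski's theorem is true when the measure
and the pieces are both restricted to the Borel sets. Call a finitely
additive probability measure a \define{mean}. Half of Tarski's proof works
for any invariant algebra of sets, and shows that if the algebra has no
invariant mean, then for some $k$ one can pack $k+1$ copies of $X$ into $k$
copies \cite[Theorem 9.1]{W}. The other half reduces $k$ to $1$ using a
matching theorem which has no Borel version. We show that the answer to the
question depends on the number of generators of the group.

\begin{thm}\label{positive}
  Suppose a group generated by $n \geq 2$ elements acts on a nonempty set
  $X$, and $\A$ is an invariant algebra of subsets of $X$. Then exactly one
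  of the following holds.
  \begin{enumerate}
  \item There is an invariant mean on $\A$.
  \item The disjoint union of $n-1$ copies of $X$ is paradoxical using pieces
  from $\A$.
  \end{enumerate}
  In particular, a Borel action of a group with two generators has a Borel
  paradoxical decomposition if and only if it has no invariant mean on the
  Borel sets.
\end{thm}

For example, suppose a group with two generators, such as the free group
$\F_2$ or $\mathrm{SL}_d(\Z)$, acts by homeomorphisms on a compact metrizable
space. An invariant mean on the Borel sets integrates continuous functions,
and so yields an invariant countably additive probability measure. Hence
every such action has either an invariant Borel probability measure or a
Borel paradoxical decomposition. If the space is the Cantor set, then in the
second case it is paradoxical using clopen pieces.

The number $n-1$ cannot be improved for any $n$.

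\begin{thm}\label{negative}
  For every $n \geq 3$ there is a free Borel action of $\F_n$ on a standard
  Borel space $X$ which has no invariant mean on the Borel sets, and such
  that $k$ copies of $X$ are not Borel paradoxical for any
  $1 \leq k \leq n-2$. The action can be taken to be hyperfinite.
  Alternatively, it can be taken to be a continuous action on the Cantor set.
\end{thm}

So the Borel version of Tarski's alternative is true for $\F_2$, and false
for its index two subgroup $\F_3$. By \cite{MU}, the actions in
Theorem~\ref{negative} do have paradoxical decompositions whose pieces have
the Baire property.

The reduction of $k$ to $1$ is one of many algebraic laws which hold for
equidecomposability with arbitrary pieces. Another is the cancellation law
$2x = 2y \Rightarrow x = y$. These are statements about the \define{type
semigroup}, the commutative monoid of equidecomposability classes, ordered by
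setting $x \leq y$ if $x + z = y$ for some $z$. The Schr\"oder-Bernstein
theorem says that this order is antisymmetric, and it remains true for Borel
pieces. Cancellation does not, by work of Truss \cite{T} and of Gardner and
Laczkovich \cite{GL}. We show that the Schr\"oder-Bernstein theorem is all
that survives. Call a commutative monoid \define{antisymmetric} if the
relation $\leq$ just defined is antisymmetric.

\begin{thm}\label{laws}
  A countable commutative monoid $M$ embeds in the Borel type semigroup of
  some Borel action if and only if $M$ is antisymmetric. In this case, there
  is a free Borel action of $\F_2$ and an embedding $\iota$ of $M$ in its
  Borel type semigroup such that $\iota(m) \leq \iota(m')$ if and only if
  $m \leq m'$.
\end{thm}

Consequently, a universal sentence in $0$, $+$ and $\leq$ holds in every
Borel type semigroup if and only if it holds in every antisymmetric
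commutative monoid.

Marks and Unger also showed that if $a$ is a nonamenable Borel action on a
Polish space, then there is a free Baire measurable action of $\F_2$ which is
\define{$a$-Lipschitz}. This means that each element of $\F_2$ agrees
piecewise with finitely many elements of the group acting via $a$.
Theorem~\ref{positive} gives a Borel counterpart of this result.

\begin{thm}\label{vnd}
  Suppose $a$ is a Borel action of a group with two generators on $X$, with
  no invariant mean on the Borel sets. Then $X$ carries a free Borel action
  of $\F_2$ which is $a$-Lipschitz.
\end{thm}

Our proof of Theorem~\ref{positive} uses no matching theorem. The Hahn-Banach
theorem gives a real valued flow along the generators which increases the
mass at every point. We turn this flow on gradually, and imitate it by moving
whole tokens, keeping the error on each edge at most $1/2$. We will see that
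a reserve of $n-1$ tokens at each point is enough to ensure that no point
runs out. Flows of this kind were used to characterize nonamenability by
Block and Weinberger \cite{BW} and by Whyte \cite{Wh}. Rounding flows is a
main step in Borel circle squaring \cite{MU2}, and keeping the accumulated
rounding error on each edge bounded is a known idea in load balancing
\cite{FGS}.

Theorems~\ref{negative} and \ref{laws} use the determinacy method of Marks
\cite{M}. A hyperfinite form of this method was developed in \cite{CJMST},
and a form for general local problems on trees in \cite{BCGGRV}. In
\cite{CJMST} it is applied to the net flow of a hypothetical
equidecomposition. This cannot prove Theorem~\ref{negative}, since a Borel
flow of the required kind exists whenever there is no invariant mean. We
instead apply the games to every intermediate stage of the motion of the
pieces, and study how their values change from one stage to the next.

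For clopen pieces, Ara and Exel \cite{AE} showed that Tarski's theorem can
fail, by embedding finitely generated conical monoids in type semigroups.
Wehrung \cite{We} has general realization theorems for actions on Boolean
algebras. The spaces in Section~\ref{sec:laws} are modeled on those of
\cite{AE}. These results give no information about Borel pieces; indeed, the
Schr\"oder-Bernstein theorem fails for clopen pieces. In the positive
direction, Bernshteyn, Bowen and Weilacher \cite{BBW} have recently shown
that paradoxical Borel sets are Borel paradoxical under a hypothesis of
finite asymptotic separation index.

\section{Definitions}\label{defns}

A \define{Borel action} is an action of a group by Borel automorphisms on a
standard Borel space. It is \define{hyperfinite} if its orbit equivalence
relation is an increasing union of Borel equivalence relations with finite
classes.

Suppose $\Gamma$ acts on $X$ and $\A$ is a $\Gamma$-invariant algebra of
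subsets of $X$. A real function on $X$ is \define{simple} if it has finite
range and its level sets are in $\A$. The group acts on simple functions by
$(\gamma f)(x) = f(\gamma^{-1} \cdot x)$. A \define{multiset} is a simple
function with values in $\N = \{0,1,\ldots\}$. We identify $A \in \A$ with
its characteristic function $\one_A$, and the disjoint union of $k$ copies of
$X$ with the constant function $k$.

For multisets $p$ and $q$, write $p \preceq q$ if there are
$A_1, \ldots, A_l \in \A$ and $\gamma_1, \ldots, \gamma_l \in \Gamma$ such
that
\begin{equation}\label{sub}
  \sum_i \one_{A_i} \leq q \quad \text{and} \quad
  \sum_i \one_{\gamma_i A_i} = p.
\end{equation}
If the inequality can be taken to be an equality, then $p$ and $q$ are
\define{equidecomposable}, written $p \sim q$. This is an equivalence
relation which respects addition, and $\gamma p \sim p$ for all $\gamma$. The
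\define{type semigroup} is the monoid of multisets modulo $\sim$, and its
order $\leq$ is the one induced by $\preceq$. We say $p$ is
\define{paradoxical} if $2p \preceq p$. So $X$ is paradoxical if it has two
disjoint subsets which are each equidecomposable with $X$. See
\cite[Chapters 8 and 9]{W} for these notions.

If $\A$ is a $\sigma$-algebra, then the usual proof of the
Schr\"oder-Bernstein theorem \cite[Theorem 3.5]{W} shows that
$p \preceq q \preceq p$ implies $p \sim q$. In this case, if $X$ is
paradoxical, then it can be partitioned into two sets which are each
equidecomposable with $X$. This is a \define{paradoxical decomposition} in
the usual sense.

From Section~\ref{sec:games} onward, $\A$ is always the algebra of Borel
sets.

\section{Rounding flows}\label{sec:flows}

In this section $\Gamma$ is generated by $s_1, \ldots, s_n$ where $n \geq 1$,
it acts on a nonempty set $X$, and $\A$ is any invariant algebra. A
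\define{flow} is a tuple $\varphi = (\varphi_1, \ldots, \varphi_n)$ of simple
functions. We think of $\varphi_i(x)$ as the amount sent from $x$ to
$s_i \cdot x$, so the net amount received at each point is
\[\partial \varphi = \sum_{i=1}^n (s_i \varphi_i - \varphi_i).\]
Note that $\partial\varphi$ has integral $0$ against every invariant mean. We
first record a standard consequence of the Hahn-Banach theorem. Its
hypothesis holds vacuously if there is no invariant mean.

\begin{lemma}\label{hb}
  Suppose $f$ is simple and $\int f \, d\mu > 0$ for every invariant mean
  $\mu$ on $\A$. Then there is a flow $\varphi$ such that
  $f + \partial \varphi > 0$ everywhere.
\end{lemma}

\begin{proof}
Give the space of simple functions the supremum norm. The everywhere positive
functions form an open convex cone $P$, and the functions $\partial\varphi$
form a subspace $W$. If $f + W$ is disjoint from $P$, then there is a linear
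functional $\Lambda$ which is positive on $P$ and at most $0$ on $f + W$.
Normalize it so that $\Lambda(1) = 1$. Since $\Lambda$ is bounded above on
$W$, it vanishes on $W$. Hence $\mu(A) = \Lambda(\one_A)$ is an invariant
mean with $\int f \, d\mu \leq 0$, which is a contradiction.
\end{proof}

Theorem~\ref{positive} is a special case of the following comparison theorem.
When $n = 1$ there is no loss, and for minimal homeomorphisms of the Cantor
set we recover a lemma of Glasner and Weiss \cite{GW}.

\begin{thm}\label{comparison}
  Suppose $p$ and $q$ are multisets and $\int p \, d\mu < \int q \, d\mu$ for
  every invariant mean $\mu$ on $\A$. Then $p \preceq q + (n-1)$.
\end{thm}

\begin{proof}
By Lemma~\ref{hb}, fix a flow $\varphi$ with $q + \partial\varphi > p$. For
$t \in [0,1]$, say that an integer valued flow $\psi$ is a \define{rounding
at time $t$} if $|\psi_i - t\varphi_i| \leq 1/2$ everywhere, for every $i$.
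For integer valued flows $\psi$ and $\psi'$, let
\[L(\psi,\psi') = q + (n-1) + \sum_{i=1}^n (s_i \psi_i - \psi'_i).\]
Suppose $\psi$ and $\psi'$ are roundings at the same time $t > 0$. The sum
contains $2n$ rounding errors, each of size at most $1/2$. Thus,
\begin{equation}\label{reserve}
  L(\psi,\psi') \geq q + t\,\partial\varphi - 1
  = (1-t)q + t(q + \partial\varphi) - 1 > tp - 1.
\end{equation}
Since $L(\psi,\psi')$ is integer valued, it is nonnegative. So it is a
multiset.

We claim that $L(\psi,\psi) \sim L(\psi',\psi')$ for such $\psi$ and $\psi'$.
Let $\psi^-$ and $\psi^+$ be their pointwise minimum and maximum. These are
also roundings at time $t$, so $L(\psi^-,\psi^+)$ is a multiset. Hence,
\begin{equation*}
\begin{split}
L(\psi,\psi) & = L(\psi^-,\psi^+) + \sum_i s_i(\psi_i - \psi^-_i)
  + \sum_i (\psi^+_i - \psi_i)\\
& \sim L(\psi^-,\psi^+) + \sum_i (\psi^+_i - \psi^-_i),
\end{split}
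\end{equation*}
because every summand in the first line is a multiset. The last expression is
symmetric in $\psi$ and $\psi'$, which proves the claim.

Since $\varphi$ takes finitely many values, there are only finitely many
$t \in (0,1)$ for which some $t\varphi_i(x)$ lies in $\Z + 1/2$. List them as
$t_1 < \dots < t_{N-1}$, and let $t_0 = 0$ and $t_N = 1$. For
$1 \leq j \leq N$, rounding $t\varphi$ to the nearest integer gives the same
flow $\psi^j$ for all $t \in (t_{j-1},t_j)$. This flow is also a rounding at
times $t_{j-1}$ and $t_j$. In particular, $\psi^1 = 0$. Applying the claim at
the times $t_1, \ldots, t_{N-1}$, we get
\[q + (n-1) = L(\psi^1,\psi^1) \sim L(\psi^2,\psi^2) \sim \dots
  \sim L(\psi^N,\psi^N).\]
Finally, $L(\psi^N,\psi^N) \geq p$ by \eqref{reserve} with $t = 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}.]
If $\mu$ is an invariant mean, then $p \preceq q$ implies
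$\int p \, d\mu \leq \int q \, d\mu$, so (1) and (2) cannot both hold. If
there is no invariant mean, apply Theorem~\ref{comparison} with $p = 2(n-1)$
and $q = 0$.
\end{proof}

\section{Games on trees}\label{sec:games}

In this section we construct a family of free actions for which a Borel
equidecomposition can be converted into a finite sequence of integer arrays.

Let $\F$ be the free group on a nonempty countable set $S$, and let
$S^{\pm} = S \cup S^{-1}$. We regard $\F$ as a tree with edges $\{g,hg\}$ for
$g \in \F$ and $h \in S^{\pm}$. Right multiplication acts by automorphisms of
this tree.

\begin{defn}
  A \define{star} is a function $\sigma \from S^{\pm} \to \N$. For a set
  $\Sigma$ of stars, let $\Sigma(h) = \{\sigma(h) : \sigma \in \Sigma\}$. A
  \define{star system} is a nonempty countable set $\Sigma$ of stars such
  that $\Sigma(h) = \Sigma(h^{-1})$ for all $h \in S^{\pm}$. A
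  \define{decoration} of a subtree $D \subset \F$ is a function
  $\xi \from D \to \Sigma$ such that $\xi(g)(h) = \xi(hg)(h^{-1})$ whenever
  $h \in S^{\pm}$ and $g, hg \in D$.
\end{defn}

So a decoration writes a number on each edge, and $\Sigma$ lists the patterns
that are allowed around a vertex. A decoration of a subtree can be extended
to any larger subtree, one vertex at a time.

Let $X(\Sigma)$ be the set of pairs $x = (\xi,\ell)$ where $\xi$ is a
decoration of $\F$, and $\ell \from \F \to 2^\N$ is an injection any two of
whose values differ in only finitely many places. This is a Borel subset of
$(\Sigma \times 2^\N)^{\F}$, and $\F$ acts on it by
$(\gamma \cdot x)(g) = x(g\gamma)$. The action is free since $\ell$ is
injective. It is also hyperfinite. Indeed, relate $x$ to $\gamma \cdot x$ if
$\ell(1)$ and $\ell(\gamma)$ agree after the first $k$ places. These
equivalence relations increase with $k$, their classes have at most $2^k$
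elements, and their union is the orbit relation.

We write $\sigma_x = \xi(1)$, so that
\begin{equation}\label{consistent}
  \sigma_x(h) = \sigma_{h \cdot x}(h^{-1}).
\end{equation}
The next lemma lets us replace a Borel function on the edges by a number
which depends only on the generator and on what is written on the edge.

\begin{lemma}\label{value}
  Let $\Sigma$ be a star system and $X = X(\Sigma)$. We can assign an integer
  $v_{h,\alpha}(c)$ to each $h \in S^{\pm}$, $\alpha \in \Sigma(h)$ and
  bounded Borel $c \from X \to \Z$ so that the following hold.
  \begin{enumerate}
  \item $v_{h,\alpha}(0) = 0$.
  \item If $c(x) + c'(h \cdot x) \leq 0$ for all $x \in X$, then
  $v_{h,\alpha}(c) + v_{h^{-1},\alpha}(c') \leq 0$.
  \item Suppose $\sigma \in \Sigma$, $H \subset S^{\pm}$ is finite, and
  $c_h \from X \to \Z$ is bounded and Borel for each $h \in H$. Then there is
  an $x \in X$ such that $\sigma_x = \sigma$ and
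  $c_h(x) \leq v_{h,\sigma(h)}(c_h)$ for all $h \in H$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Give the elements of $S$ distinct positive integer lengths, and measure
distance in the tree using these lengths. Then all balls are finite.

A \define{condition} consists of a finite subtree $D$, a decoration of $D$,
and an injective labeling of $D$ by finite binary strings which all have the
same length. A condition $P'$ \define{extends} $P$ if its subtree and
decoration extend those of $P$, and there is a single string $z$, possibly
empty, such that the $P'$-label of each vertex of $P$ is its $P$-label
followed by $z$. This relation is transitive. A condition can be extended to
any larger finite subtree, by appending a long enough string to the old
labels and giving unused labels to the new vertices. If the subtrees in an
increasing sequence of conditions exhaust $\F$, then the lengths of the
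labels tend to infinity, and the sequence converges to an element of $X$.

For $h \in S^{\pm}$ and $\alpha \in \Sigma(h)$ we define a game $G(h,\alpha)$
between two players, Near and Far. Removing the edge $\{1,h\}$ splits the
tree into two halves. Near owns the half containing $1$, and his \define{base}
is $1$. Far owns the other half $T_h$, and her base is $h$. Near begins if
$h \in S$, and Far begins if $h \in S^{-1}$. The players alternately play
conditions, each extending the previous one. We number each player's moves
$0,1,2,\ldots$, and impose the following rules.
\begin{itemize}
\item A player may only add vertices in the half which that player owns.
\item Move $k$ of a player must include every vertex in that player's half at
distance at most $k$ from that player's base.
\item The decoration must have $\xi(1)(h) = \alpha$ and
$\xi(h)(h^{-1}) = \alpha$, once these are defined.
\end{itemize}
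Note that a player who lengthens the labels does so in both halves. There is
always a legal move, and there are countably many possible moves. Each run
converges to an \define{outcome} $x \in X$, which depends continuously on the
run. Let $v_{h,\alpha}(c)$ be the least integer $j$ such that Far has a
strategy in $G(h,\alpha)$ ensuring $c(x) \leq j$. This exists since $c$ is
bounded, and (1) is clear.

To prove (2), let $j = v_{h,\alpha}(c)$. Far cannot ensure $c(x) \leq j-1$.
So by Martin's theorem that Borel games are determined \cite{Mar}, Near has a
strategy ensuring $c(x) \geq j$, and hence $c'(h \cdot x) \leq -j$. Right
multiplication by $h^{-1}$ turns $G(h,\alpha)$ into $G(h^{-1},\alpha)$,
exchanging the names of the players and changing the outcome from $x$ to
$h \cdot x$. It therefore turns this strategy into a strategy for Far which
witnesses $v_{h^{-1},\alpha}(c') \leq -j$.

To prove (3), fix for each $h \in H$ a strategy for Far in $G(h,\sigma(h))$
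ensuring $c_h(x) \leq v_{h,\sigma(h)}(c_h)$. We will play against all these
strategies at once, maintaining a single current condition. We use that the
halves $T_h$ are pairwise disjoint.

For $h \in H \cap S^{-1}$, Far's move $0$ is a condition $P_h$ whose subtree
lies in $T_h$ and contains $h$. Join these subtrees to the vertex $1$, and
give $1$ the star $\sigma$. By the third rule, this is a decoration. Append a
string $z_h$ to all the labels of each $P_h$, and choose a label for $1$, so
that all labels have the same length and their last few bits distinguish the
different $P_h$ from each other and from the vertex $1$. The result extends
every $P_h$, and is our first current condition. Next, for each
$h \in H \cap S$ in turn, play the current condition as Near's move $0$ in
$G(h,\sigma(h))$, and replace it with Far's response.

Now let $k \geq 1$, and suppose Far has just made her move $k-1$ in each
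game. Extend the current condition by the vertices at distance at most $k$
from $1$ which are not in $\bigcup_{h \in H} T_h$. By the second rule, it now
contains every vertex at distance at most $k$ from $1$. For each $h \in H$ in
turn, play the current condition as Near's next move in $G(h,\sigma(h))$, and
replace it with Far's response, which is her move $k$. Near's move here has
number $k$ or $k-1$. It is legal, since it extends Far's previous move in
this game and no vertices of $T_h$ have been added in the meantime.

The current conditions converge to some $x \in X$ with $\sigma_x = \sigma$,
and $x$ is the outcome of all the games. Hence $x$ is as required.
\end{proof}

We now apply Lemma~\ref{value} to the successive stages of an
equidecomposition. We identify a bounded function $p \from \Sigma \to \N$
with the Borel multiset $x \mapsto p(\sigma_x)$.

\begin{lemma}\label{arrays}
  Suppose $p, q \from \Sigma \to \N$ are bounded and $p \preceq q$ in
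  $X(\Sigma)$ using Borel pieces. Then there is a finite sequence
  $v^0, \ldots, v^N$ of arrays of integers
  $v^t = (v^t_{h,\alpha} : h \in S^{\pm}, \alpha \in \Sigma(h))$ with the
  following properties.
  \begin{enumerate}
  \item[(a)] $v^0 = 0$, and for each $t < N$, all entries in which $v^t$ and
  $v^{t+1}$ differ have the same first index $h$.
  \item[(b)] $v^t_{h,\alpha} + v^t_{h^{-1},\alpha} \leq 0$ for all $t$, $h$
  and $\alpha$.
  \item[(c)] For every $\sigma \in \Sigma$, the number
  $q(\sigma) + \sum_{h} v^t_{h,\sigma(h)}$ is nonnegative for all $t$, and is
  at least $p(\sigma)$ for $t = N$.
  \end{enumerate}
\end{lemma}

The sum in (c) has finitely many nonzero terms by (a).

\begin{proof}
Fix Borel sets $A_i$ and group elements $\gamma_i$ as in \eqref{sub}. We move
the pieces $A_i$ to $\gamma_i A_i$ one after another, and one letter of
$\gamma_i$ at a time. As we do this, we update functions
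$c_h \from X(\Sigma) \to \Z$ for $h \in S^{\pm}$, which are initially $0$.
Moving a piece from its current position $B$ to $hB$ takes two steps. In the
first the piece \define{departs}, and we subtract $\one_B$ from $c_h$. In the
second it \define{arrives}, and we add $\one_{hB}$ to $c_{h^{-1}}$. Let $N$
be the total number of steps, and let $c^t_h$ be the function $c_h$ after $t$
steps. Define
\[v^t_{h,\alpha} = v_{h,\alpha}(c^t_h).\]

Only one function $c_h$ changes at each step, so (a) follows from
Lemma~\ref{value}(1). For every $h$ and $x$, the number
$c_h(x) + c_{h^{-1}}(h \cdot x)$ is $0$ after each arrival, and is $0$ or
$-1$ after each departure. So (b) follows from Lemma~\ref{value}(2).

The function $q + \sum_h c^t_h$ is the sum of $q - \sum_i \one_{A_i}$ and the
characteristic functions of the current positions of the pieces which are not
in transit. Hence it is nonnegative, and is at least $p$ when $t = N$. Let
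$H$ be the finite set of $h$ for which $c_h$ ever changes. Given $\sigma$ and
$t$, Lemma~\ref{value}(3) gives an $x$ with $\sigma_x = \sigma$ and
\[q(\sigma) + \sum_{h \in H} v^t_{h,\sigma(h)} \geq
  q(\sigma_x) + \sum_{h \in H} c^t_h(x).\]
This proves (c).
\end{proof}

\section{The failure of Tarski's alternative}\label{sec:negative}

The examples in Theorem~\ref{negative} are spaces of integer flows in which
every vertex receives more than it sends.

\begin{proof}[Proof of Theorem~\ref{negative}.]
Let $S = \{s_1, \ldots, s_n\}$, and let $\Sigma$ be the set of all
$\sigma \from S^{\pm} \to \{0, \ldots, n\}$ such that
\begin{equation}\label{ponzi}
  \sum_{i=1}^n \big(\sigma(s_i^{-1}) - \sigma(s_i)\big) \geq 1.
\end{equation}
We can give $\sigma(s_i)$ and $\sigma(s_i^{-1})$ any common value and use
another generator to satisfy \eqref{ponzi}. So $\Sigma(h) = \{0,\ldots,n\}$
for all $h$, and $\Sigma$ is a star system. The action of $\F_n$ on
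$X = X(\Sigma)$ is free and hyperfinite. By \eqref{consistent} and
\eqref{ponzi}, the flow $\varphi_i(x) = \sigma_x(s_i)$ has
$\partial\varphi \geq 1$. Hence there is no invariant mean on the Borel sets.

Suppose for a contradiction that $k$ copies of $X$ are Borel paradoxical,
where $1 \leq k \leq n-2$. Then $k+1 \preceq k$, and adding a constant to
both sides gives $n-1 \preceq n-2$. Apply Lemma~\ref{arrays} with $p = n-1$
and $q = n-2$.

Say that a generator $s \in S$ is \define{lossy} at time $t$ if there are
$\alpha, \beta \in \{0,\ldots,n\}$ such that $|\alpha - \beta| \leq 1$ and
\[v^t_{s,\alpha} + v^t_{s^{-1},\beta} \leq -1.\]
Suppose $s$ is not lossy at time $t$. Taking $\alpha = \beta$ and using (b),
we get $v^t_{s^{-1},\beta} = -v^t_{s,\beta}$ for all $\beta$. It follows that
$v^t_{s,\alpha} \geq v^t_{s,\beta}$ whenever $|\alpha - \beta| \leq 1$, so
$v^t_{s,\alpha}$ does not depend on $\alpha$. Thus, for such an $s$,
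\begin{equation}\label{flat}
  v^t_{s,\alpha} + v^t_{s^{-1},\beta} = 0 \quad \text{for all } \alpha, \beta.
\end{equation}

We claim there is no time $t$ at which exactly $n-1$ generators are lossy. If
there were, define a star $\sigma$ by letting $(\sigma(s),\sigma(s^{-1}))$ be
a witnessing pair $(\alpha,\beta)$ for each lossy $s$, and $(0,n)$ for the
remaining generator. The sum in \eqref{ponzi} is at least $n - (n-1)$, so
$\sigma \in \Sigma$. But by \eqref{flat},
\[q(\sigma) + \sum_h v^t_{h,\sigma(h)} \leq (n-2) - (n-1) < 0,\]
which contradicts (c).

By (a), no generator is lossy at time $0$, and the number of lossy generators
changes by at most one at each step. So by the claim, it never exceeds $n-2$.
In particular, some $s$ is not lossy at time $N$. Let $\sigma \in \Sigma$ be
the star with $\sigma(s^{-1}) = 1$ and all other values $0$. Using
\eqref{flat} for $s$ and (b) for the other generators, we get
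\[q(\sigma) + \sum_h v^N_{h,\sigma(h)} \leq n-2 < p(\sigma).\]
This also contradicts (c).

It remains to find a continuous example. For each $\gamma \neq 1$, the Borel
graph on $X$ with edges $\{x, \gamma \cdot x\}$ has degree at most $2$, so it
has a Borel $3$-coloring $\kappa_\gamma$ by \cite[Proposition 4.6]{KST}. Let
$K$ be the compact space $\Sigma \times 3^{\F_n \setminus \{1\}}$, and define
an equivariant Borel map $\pi \from X \to K^{\F_n}$ by
\[\pi(x)(g) = \big(\sigma_{g \cdot x},
  (\kappa_\gamma(g \cdot x))_{\gamma \neq 1}\big).\]
Let $Y$ be the closure of $\pi(X)$. For each $y \in Y$ and $\gamma \neq 1$,
the $\gamma$th colors of $y(1)$ and $y(\gamma)$ are different, since this is
a closed condition. So the action on $Y$ is free. Similarly, the first
coordinates of each $y \in Y$ form a decoration, so $Y$ has a flow with
$\partial\varphi \geq 1$. Letting $\F_n$ act trivially on $2^\N$, we get a
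free continuous action on the Cantor set $Y \times 2^\N$ with no invariant
mean on the Borel sets. A Borel witness to $2k \preceq k$ for this action
would pull back to one for $X$ under $x \mapsto (\pi(x),0)$.
\end{proof}

If we do not ask for freeness, it follows that the Borel version of Tarski's
alternative fails for every group which maps onto $\F_3$.

\section{The laws of Borel equidecomposability}\label{sec:laws}

We now use a star system which encodes the addition table of a monoid. The
arrays from Lemma~\ref{arrays} will become a calculation in this monoid.

\begin{proof}[Proof of Theorem~\ref{laws}.]
Borel type semigroups are antisymmetric by the Schr\"oder-Bernstein theorem,
and submonoids of antisymmetric monoids are antisymmetric. Conversely,
suppose $M \neq \{0\}$ is countable and antisymmetric, and let
$M_+ = M \setminus \{0\}$. By antisymmetry, $M_+$ is closed under addition.

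Let $S$ have two elements $s_{r,0}$ and $s_{r,1}$ for each pair
$r = (r_0,r_1) \in M_+^2$. For $m \in M_+$, say that
$\sigma \from S^{\pm} \to \{0,1\}$ has \define{kind $m$} if
\begin{itemize}
\item $\sigma(s_{r,i}^{-1}) = 1$ if and only if $r_i = m$,
\item $\sigma(s_{r,0}) + \sigma(s_{r,1})$ is $1$ if $r_0 + r_1 = m$, and is
$0$ otherwise, and
\item $\sigma(s_{r,1}) = 0$ for all but finitely many $r$.
\end{itemize}
A star has at most one kind. Let $\Sigma$ consist of the zero star together
with all stars that have a kind. Then $\Sigma$ is countable and
$\Sigma(h) = \{0,1\}$ for all $h$, so $\Sigma$ is a star system.

Let $A_m$ be the set of $x \in X(\Sigma)$ such that $\sigma_x$ has kind $m$,
and let $A_0 = \emptyset$. For each $r$, the two sets
$\{x : \sigma_x(s_{r,i}) = 1\}$ partition $A_{r_0 + r_1}$. By
\eqref{consistent}, $s_{r,i}$ maps the $i$th of these sets onto $A_{r_i}$.
Hence, the map $\iota$ sending $m$ to the type of $A_m$ is a homomorphism. We
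will show that $A_d \preceq A_e$ implies $d \leq e$. Since $M$ is
antisymmetric, this also shows that $\iota$ is injective.

The sets $A_m$ for $m \in M_+$ are nonempty by Lemma~\ref{value}(3), so we
may assume $d, e \in M_+$. Apply Lemma~\ref{arrays} with $p$ and $q$ the
characteristic functions of the stars of kinds $d$ and $e$ respectively.
Property (c) for the zero star gives $\sum_h v^t_{h,0} \geq 0$. So by (b),
$v^t_{h,0} = -v^t_{h^{-1},0}$ for all $t$ and $h$. By (a), at most one of
these two entries changes at any step, and hence neither does. Thus,
$v^t_{h,0} = 0$ for all $t$ and $h$.

Now let
\[\lambda^t_r = \min_{i \in \{0,1\}} v^t_{s_{r,i},1} \quad \text{and} \quad
  \rho^t_r = \max_{i \in \{0,1\}} v^t_{s_{r,i}^{-1},1}.\]
These vanish for all but finitely many $r$. Applying (b) to an $i$ which
attains the maximum, we see that $\lambda^t_r + \rho^t_r \leq 0$. For
$m \in M_+$, let
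\[w^t_m = \delta_{m,e} + \sum_{r \,:\, r_0 + r_1 = m} \lambda^t_r
  + \sum_{(r,i) \,:\, r_i = m} \rho^t_r,\]
where $\delta_{m,e}$ is $1$ if $m = e$ and $0$ otherwise. Consider the star
$\sigma$ of kind $m$ which, for each $r$ with $r_0 + r_1 = m$, has
$\sigma(s_{r,i}) = 1$ for the least $i$ attaining the minimum in
$\lambda^t_r$. Then $w^t_m \geq q(\sigma) + \sum_h v^t_{h,\sigma(h)}$. So by
(c), every $w^t_m$ is nonnegative, and $w^N_d \geq 1$.

We can therefore define an element of $M$ by the finite sum
\[u^t = \sum_{m \in M_+} w^t_m \, m
  + \sum_{r \in M_+^2} (-\lambda^t_r - \rho^t_r)(r_0 + r_1),\]
in which all the coefficients are in $\N$. We claim that $u^t = u^{t+1}$. By
(a), at most one of the numbers $\lambda_r$, $\rho_r$ for $r \in M_+^2$ is
different at these two times. Suppose it differs by $j > 0$, and pass from
the time when it is smaller to the time when it is larger. The second sum
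loses $j$ copies of $r_0 + r_1$. The first sum gains $j$ copies of
$r_0 + r_1$ if the number is $\lambda_r$, and gains $j$ copies of each of
$r_0$ and $r_1$ if it is $\rho_r$. In both cases the total is unchanged,
which proves the claim. Hence $d \leq u^N = u^0 = e$.

To finish, embed $\F$ in $\F_2$ and take the induced action of $\F_2$. This
is a free Borel action containing $X(\Sigma)$ as an $\F$-invariant Borel
subset, and each element of $\F_2 \setminus \F$ moves $X(\Sigma)$ to a set
disjoint from it. So the relations $\sim$ and $\preceq$ on multisets
supported in $X(\Sigma)$ are the same for the two actions.
\end{proof}

If a universal sentence fails in some antisymmetric commutative monoid, then
it fails in a countable one by the L\"owenheim-Skolem theorem. It then fails
in a Borel type semigroup by Theorem~\ref{laws}. This proves the statement
about universal sentences in the introduction.

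For an example, let $M = \{0,1,\ldots,k\}$ with addition truncated at $k$. We
obtain a Borel set $A$ in a free action of $\F_2$ such that for $j \geq 1$,
$j$ copies of $A$ are Borel paradoxical if and only if $j \geq k$. No
invariant finitely additive measure on the Borel sets gives $A$ measure $1$.
So it is essential in Theorem~\ref{positive} that we consider the whole
space. For another, let $M$ be the submonoid of $\N$ generated by $2$ and
$3$. We obtain Borel sets $A$ and $B$ such that three copies of $A$ are Borel
equidecomposable with two copies of $B$, but $A$ is not Borel
equidecomposable with any subset of $B$.

We remark that the Borelness of the pieces was used only to know that our
games are determined. Under $\mathsf{ZF} + \mathsf{DC} + \mathsf{AD}$, the
proofs of Theorems~\ref{negative} and \ref{laws} apply to arbitrary pieces.

\section{Lipschitz actions of the free group}\label{sec:vnd}

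Theorem~\ref{vnd} follows from Theorem~\ref{positive} and the next lemma. As
in \cite{Wh} and \cite[Section 6]{MU}, we first build a graph with at most
one cycle in each component, and then remove the cycles.

\begin{lemma}
  If a Borel action $a$ on $X$ has a Borel paradoxical decomposition, then
  $X$ carries a free $a$-Lipschitz Borel action of $\F_2$.
\end{lemma}

\begin{proof}
Let $S = \{s_1,s_2\}$ freely generate $\F_2$. Since $1 \sim 2$, we also have
$1 \sim 3 \sim 4$. So we can partition $X$ into Borel sets $X_h$ for
$h \in S^{\pm}$ such that each $X_h$ and each $X \setminus X_h$ is Borel
equidecomposable with $X$. Let $s \in S$ act on $X$ by combining an
equidecomposition of $X \setminus X_{s^{-1}}$ with $X_s$ and an
equidecomposition of $X_{s^{-1}}$ with $X \setminus X_s$. This defines an
$a$-Lipschitz Borel action of $\F_2$ in which
$h(X \setminus X_{h^{-1}}) = X_h$ for all $h \in S^{\pm}$.

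Define the \define{parent} of $x \in X_h$ to be $h^{-1}x$. Then $x$ has the
three children $h'x \in X_{h'}$ for $h' \neq h^{-1}$. Consider the multigraph
with an edge from $x$ to $sx$ for each $x \in X$ and $s \in S$. Each edge is
the edge to the parent for exactly one of its two ends. So each connected
component has at most one cycle, counting loops and double edges, and this
cycle is a periodic orbit of the parent function. The action is free on the
acyclic components.

Suppose a component has a cycle. Choose an edge of the cycle, say from $x_0$
to $sx_0$ where $s \in S$, and let $s'$ be the other element of $S$. Choose a
child of $x_0$ which is not on the cycle, and a child $z$ of this vertex
which lies in $X_{s'} \cup X_{(s')^{-1}}$. There are finitely many
possibilities in each component, so these choices can be made in a Borel way.
The points $sz, s^2z, \ldots$ and $s^{-1}z, s^{-2}z, \ldots$ form two
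disjoint chains of descendants of $z$. Let $x_k = s^{k-1}z$ and
$x_{-k} = s^{-k}z$ for $k \geq 1$.

Deleting the $s$-edges from $x_k$ to $sx_k$ for all $k \in \Z$ splits the
component into trees $C_k$ with $s^k z \in C_k$, where $C_0$ also contains
$x_0$ and $sx_0$. We change the permutation $s$ so that it sends $x_k$ to the
old value of $sx_{k+1}$ for each $k \in \Z$. The new edges join $C_1$ and
$C_{-1}$ to $C_0$, and for $k \geq 2$ they join $C_k$ to $C_{k-2}$ and
$C_{-k}$ to $C_{-k+2}$. So the component becomes a tree. After doing this in
every component with a cycle, we have a free Borel action of $\F_2$. It is
$a$-Lipschitz, since the ends of each new edge were at distance at most $4$
in the old graph.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} P. Ara and R. Exel, \emph{Dynamical systems associated to
separated graphs, graph algebras, and paradoxical decompositions}, Adv. Math.
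\textbf{252} (2014), 748--804.

\bibitem{BBW} A. Bernshteyn, M. Bowen, and F. Weilacher, \emph{Measurable
matchings in unbalanced graphs}, preprint (2026), arXiv:2606.11558.

\bibitem{BW} J. Block and S. Weinberger, \emph{Aperiodic tilings, positive
scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. \textbf{5}
(1992), 907--918.

\bibitem{BCGGRV} S. Brandt, Y.-J. Chang, J. Greb\'ik, C. Grunau,
V. Rozho\v{n}, and Z. Vidny\'anszky, \emph{Local problems on trees from the
perspectives of distributed algorithms, finitary factors, and descriptive
combinatorics}, 13th Innovations in Theoretical Computer Science Conference
(ITCS 2022).

\bibitem{CJMST} C. T. Conley, S. Jackson, A. S. Marks, B. Seward, and
R. D. Tucker-Drob, \emph{Hyperfiniteness and Borel combinatorics}, J. Eur.
Math. Soc. \textbf{22} (2020), 877--892.

\bibitem{FGS} T. Friedrich, M. Gairing, and T. Sauerwald, \emph{Quasirandom
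load balancing}, SIAM J. Comput. \textbf{41} (2012), 747--771.

\bibitem{GL} R. J. Gardner and M. Laczkovich, \emph{The Banach-Tarski theorem
on polygons, and the cancellation law}, Proc. Amer. Math. Soc. \textbf{109}
(1990), 1097--1102.

\bibitem{GW} E. Glasner and B. Weiss, \emph{Weak orbit equivalence of Cantor
minimal systems}, Internat. J. Math. \textbf{6} (1995), 559--579.

\bibitem{KST} A. S. Kechris, S. Solecki, and S. Todorcevic, \emph{Borel
chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem{M} A. S. Marks, \emph{A determinacy approach to Borel
combinatorics}, J. Amer. Math. Soc. \textbf{29} (2016), 579--600.

\bibitem{MU} A. Marks and S. Unger, \emph{Baire measurable paradoxical
decompositions via matchings}, Adv. Math. \textbf{289} (2016), 397--410.

\bibitem{MU2} A. Marks and S. Unger, \emph{Borel circle squaring}, Ann. of
Math. (2) \textbf{186} (2017), 581--605.

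\bibitem{Mar} D. A. Martin, \emph{Borel determinacy}, Ann. of Math. (2)
\textbf{102} (1975), 363--371.

\bibitem{T} J. K. Truss, \emph{The failure of cancellation laws for
equidecomposability types}, Canad. J. Math. \textbf{42} (1990), 590--606.

\bibitem{W} S. Wagon, \emph{The Banach-Tarski paradox}, Cambridge University
Press, Cambridge, 1993.

\bibitem{We} F. Wehrung, \emph{Refinement monoids, equidecomposability types,
and Boolean inverse semigroups}, Lecture Notes in Mathematics, vol. 2188,
Springer, Cham, 2017.

\bibitem{Wh} K. Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the
von Neumann conjecture}, Duke Math. J. \textbf{99} (1999), 93--112.

\end{thebibliography}

\end{document}
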